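# Segal's theorem for rationally connected varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the space of based rational curves on any smooth projective rationally connected variety $X$, stabilized by gluing one fixed curve, is homotopy equivalent to $\Omega^2X$. Among simply connected projective manifolds this property characterizes rational connectedness. This answers the stability question of Cohen, Jones and Segal for projective manifolds with a very general base point. We also treat source curves of any genus, sections of rationally connected fibrations with singular fibres, and smooth loci of klt Fano varieties.

## 1. Introduction

We work over $\mathbb C$. Fano manifolds are rationally connected [Ca, KMM], and Zhang [Zh] extended this to log Fano varieties. Thus these varieties have enough rational curves to join their points. We show that on a rationally connected manifold, rational curves recover the whole homotopy type of the space of continuous $2$-spheres.

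Let $X$ be smooth and projective. Let $\operatorname{Hol}(X)\subset\Omega^2X$ be the space of morphisms $\mathbb P^1\to X$ sending a fixed point to $x_0$. If $x_0$ is very general, all these morphisms are free [Ko, II.3.11]. Each $r\in\operatorname{Hol}(X)$ then defines, up to homotopy, a *gluing map*
$$S_r:\operatorname{Hol}(X)\to\operatorname{Hol}(X),$$
which attaches $r$ near the base point and smooths the node (§2). On $\Omega^2X$ the corresponding operation is translation by $[r]$, which is invertible. So the mapping telescope $\operatorname{Hol}(X)_\infty$ of $S_r$ maps to $\Omega^2X$.

**Theorem A.** *Let $X$ be a smooth simply connected projective variety of positive dimension, and let $x_0\in X$ be very general. The following are equivalent.*

1. *$X$ is rationally connected.*
2. *For some $r$, the map $\operatorname{Hol}(X)_\infty\to\Omega^2X$ is a homotopy equivalence.*
3. *The map $H_*(\operatorname{Hol}(X);\mathbb Z)\to H_*(\Omega^2X;\mathbb Z)$ becomes an isomorphism after inverting all gluing maps.*

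Smooth projective rationally connected varieties are simply connected. So (2) holds for every Fano manifold and, by [Zh], for every projective resolution of a log Fano variety. In particular, the $k$-th homotopy group of the stabilized space of rational curves is $\pi_{k+2}(X)$.

Theorem A follows from a statement about sections. Let $\Sigma$ be a smooth connected projective curve, and let $\pi:Y\to\Sigma$ be a smooth morphism from a quasi-projective variety. Put $T=T_{Y/\Sigma}$. For $b\in\Sigma$ and $y_0\in Y_b$, set
$$\Gamma=\{\text{continuous sections }f\text{ with }f(b)=y_0\},$$
$$\operatorname{Sec}=\{f\in\Gamma\text{ algebraic}: H^1(\Sigma,f^*T(-b))=0\}.$$
A free rational curve $r$ in $Y_b$ through $y_0$ defines a gluing operator $S=S_r$ on the sets of homotopy classes $[P,\operatorname{Sec}]$ and $[P,\Gamma]$, for every finite CW complex $P$. On $[P,\Gamma]$ it is bijective.

**Theorem B.** *Suppose that the general fibre of $\pi$ is irreducible, has positive dimension, and contains a very free rational curve. For all but finitely many $b$, and every $y_0\in Y_b$, there is a very free rational curve $r$ in $Y_b$ through $y_0$ with the following properties.*

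1. *For every finite CW complex $P$, the map*
$$\varinjlim_S\,[P,\operatorname{Sec}]\longrightarrow\varinjlim_S\,[P,\Gamma]\cong[P,\Gamma]$$
*is bijective.*
2. *$\varinjlim_S H_*(\operatorname{Sec};\mathbb Z)\cong H_*(\Gamma;\mathbb Z)$.*
3. *If $Y=\Sigma\times V$, then every $b$ is allowed, and the telescope $\operatorname{Sec}_\infty$ is homotopy equivalent to $\Gamma=\operatorname{Map}_*(\Sigma,V)$.*

No properness is assumed. For example, $Y$ may be the smooth locus of any projective rationally connected fibration over $\Sigma$.

**Corollary C.** *Let $V$ be the smooth locus of a klt Fano variety of positive dimension. Every point of $V$ lies on a very free rational curve contained in $V$. For any base point, the space of based free rational curves in $V$, stabilized by a suitable $r$, is homotopy equivalent to $\Omega^2V$.*

There are also consequences in finite degree. Subscripts denote homology classes of curves.

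**Corollary D.** *Let $X$ and $r$ satisfy Theorem A(2), and fix $k$ and $\alpha\in H_2(X;\mathbb Z)$. For all large $N$, the map*
$$H_k(\operatorname{Hol}_{\alpha+N[r]}(X);\mathbb Z)\to H_k(\Omega^2_{\alpha+N[r]}X;\mathbb Z)$$
*is split surjective. Its kernel is killed by a power of $S_r$.*

The kernel need not vanish, so stabilization is necessary in this generality. A general point of a smooth cubic threefold lies on six lines, each with trivial normal bundle. The $d$-fold covers of these lines give six connected components of $\operatorname{Hol}_d(X)$ for every $d\ge1$, whereas $\Omega^2_dX$ is connected. We do not address the stronger question of whether, for Fano $X$, one gets isomorphisms in each large degree after deleting such exceptional curves.

### Previous results

Segal [Se] proved the comparison for projective spaces. It was extended to Grassmannians [Ki], flag manifolds [Gr, BHMM], toric varieties [Gu], and certain varieties with a dense orbit of a solvable group [BHM]. Cohen, Jones and Segal [CJS] asked which simply connected manifolds have the property that the limit of $\operatorname{Hol}(X)$ under gluing is $\Omega^2X$.

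More recent work, motivated by Manin's conjecture, concerns affine hypersurfaces of very low degree [BS], and certain blow-ups and del Pezzo surfaces [DT, DLTT]; see the survey [Tan]. Many of these results give explicit ranges in finite degree, but they depend on special descriptions of the target. To my knowledge, the stable comparison was not known for general Fano manifolds.

For arbitrary rationally connected targets, Du, Guo and Xie [DGX] recently proved approximation theorems for individual maps from curves. Hu and Wu [HW1] used their method to prove the integral Hodge conjecture for one-cycles; see also [HW2, Wu]. Surjectivity in Theorem B(1) for $P$ a point is a statement of this kind. Rationally connected projective manifolds have also been shown to be Oka [ADGWX], a property that concerns Stein sources. What is new here is the comparison for compact source curves and families of arbitrary dimension.

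### Method

The idea of cancelling an error term by inserting many bubbles comes from Taubes [Tau], Donaldson [Do] and Gournay [Go]. From [DGX], as presented in [HW1], I take two devices: spheres with prescribed first jet, and a semilinear equation whose coefficient is controlled in $L^4$.

Families raise a further problem. The available spheres exist only locally in the parameter, and the number of bubbles must stay constant. We superpose locally defined bubbles on disjoint lattices, with weights from a partition of unity. When a weight becomes zero, the bubble becomes a tooth of a nodal curve. We then carry that tooth to the base point along its own track. Section 3 constructs spheres that can be carried along any path.

Apart from the use of [Xu] in Corollary C, the proofs do not rely on the recent preprints cited.

## 2. Gluing

Let $\pi:Y\to\Sigma$ be smooth and quasi-projective of relative dimension $n\geq 1$. A *sphere* is a morphism $r$ from $\mathbb P^1$ to a fibre of $\pi$. It is *free* if $r^*T$ is globally generated, and *very free* if $r^*T$ is ample. Let $\mathcal M$ be the scheme of free spheres.

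We use standard deformation theory [Ko, II.1.7, II.3]. The map $\operatorname{ev}:\mathcal M\to Y$, $r\mapsto r(0)$, is smooth; write $\mathcal M_y$ for its fibres. At a very free sphere, the map $r\mapsto(r(0),r'(0))\in T$ is smooth. Deformations of a very free sphere fixing $r(0)$ sweep out a set containing an open subset of the fibre of $\pi$.

We also use an elementary extension property.

**(E)** *Let $E\to B$ be a submersion of manifolds, let $Z\to B$ be a continuous map from a metrizable space, and let $Z_0\subset Z$ be closed. Every lift $Z_0\to E$ extends to a lift on a neighbourhood of $Z_0$.*

Indeed, $E$ embeds over $B$ as a fibrewise neighbourhood retract in $B\times\mathbb R^m$, and Tietze's theorem applies.

### Combs

Fix a coordinate disc $D=\{|z|<1\}\subset\Sigma$ centred at $b$, and put $D^*=D\setminus\{b\}$. Let
$$B_N=\{(a,\lambda)\in (D^*)^N\times\mathbb C^N: a_i\ne a_k\text{ for }i\ne k\}.$$
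Blow up $\Sigma\times B_N$ along the loci $\{z=a_i,\ \lambda_i=0\}$. This gives a flat family of nodal curves $C_{a,\lambda}\to\Sigma$. Near $a_i$, the curve is
$$(z-a_i)w=\lambda_i,\qquad w\in\mathbb P^1.$$
If $\lambda_i\neq0$, this is just a disc in $\Sigma$. If $\lambda_i=0$, a copy of $\mathbb P^1$, called a *tooth*, is attached to $a_i$ at $w=0$. The family is the restriction of an algebraic one, with $\lambda_i$ viewed as a tangent vector at $a_i$.

A *comb family* over a finite complex $P$ consists of:

- a continuous map $(a,\lambda):P\to B_N$ with all $\lambda_i$ real and nonnegative;
- maps $c_p:C_{a(p),\lambda(p)}\to Y$ over $\Sigma$, continuous on the total space, with $c_p(b)=y_0$.

It is *regular* if each $c_p$ is holomorphic and $H^1(c_p^*T(-b))=0$. This holds whenever the restriction to the component $\Sigma$ belongs to $\operatorname{Sec}$ and the teeth are free spheres.

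By deformation theory, regular combs form a manifold that submerses onto $B_N$. Its topology is that of uniform convergence. To see this, note that a Hilbert scheme limit of uniformly convergent graphs contains the reduced limiting graph and has the same Hilbert polynomial, so equals it.

By (E), a comb family extends over $P\times[0,\varepsilon]$ with parameters $(a,\lambda+t(1,\dots,1))$. For regular families, apply (E) to the submersion just described. For arbitrary families, apply it to $Y\to\Sigma$, keeping the value at $b$ fixed. When $t>0$ all the curves are $\Sigma$. We obtain the *smoothing*
$$[c]\in[P,\Gamma],\qquad\text{and}\qquad [c]\in[P,\operatorname{Sec}]\ \text{ if $c$ is regular}.$$
Applying (E) over $P\times[0,1]$, with prescribed extensions at both ends, shows that $[c]$ is independent of the extension. It also shows that $[c]$ is invariant under homotopies of comb families, regular ones in the second case. Smoothing is natural in $P$.

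### The operator $S$

Let $r\in\mathcal M_{y_0}$. Choose a continuous section $\sigma:W\to\mathcal M$ of $\operatorname{ev}$ on an open neighbourhood of $y_0$, with $\sigma(y_0)=r$.

Given $f:P\to\Gamma$, choose a closed disc $\Delta$ about $b$ with $f_p(\Delta)\subset W$ for all $p$. Attach the tooth $\sigma(f_p(a))$ at an interior point $a\ne b$ of $\Delta$. Define $Sf$ to be the smoothing of this comb family.

This defines compatible natural operators on $[P,\Gamma]$ and $[P,\operatorname{Sec}]$, and hence on homology. They do not depend on $a$, $\Delta$ or, by (E), on $\sigma$. A change of coordinate multiplies the smoothing parameter by an element of the connected group $\mathbb C^*$, so they do not depend on $D$ either.

**Lemma 2.1.**

1. *$S^Nf$ is the smoothing of the comb with teeth $\sigma(f_p(a_i))$ at any $N$ distinct points of $\Delta\setminus\{b\}$.*
2. *The operators $S_r$, for $r\in\mathcal M_{y_0}$, commute.*
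3. *$S$ is bijective on $[P,\Gamma]$.*

*Proof.* The configuration space of a punctured disc is connected, so we may assume $|a_N|<|a_i|$ for $i<N$. Smooth the first $N-1$ nodes slightly, using $\sigma$ to keep the last tooth attached. This is a homotopy of comb families, regular if $f$ takes values in $\operatorname{Sec}$. By induction it ends at a comb defining $S(S^{N-1}f)$. This proves (1). The same argument with two different teeth proves (2).

For (3), let $m:\Delta\to\mathbb P^1$ be continuous and zero near $\partial\Delta\cup\{b\}$. Put $f^m_p(z)=\sigma(f_p(z))(m(z))$ on $\Delta$, and $f_p^m=f_p$ elsewhere. The class of $f^m$ depends only on the degree of $m$. Degrees add when this operation is repeated on a smaller disc, so we get an action of $\mathbb Z$ on $[P,\Gamma]$. Cutting off $m=\lambda/(z-a)$ shows that $S$ is the action of $1$. ∎

If $Y=\Sigma\times V$, this is the usual action of $[r]\in\pi_2(V)$ on based maps.

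## 3. Spheres that can be carried along any path

**Lemma 3.1.** *Suppose that the general fibre of $\pi$ is irreducible and that each of its points lies on a very free sphere. There is a dense Zariski open $\Sigma^\circ\subset\Sigma$, and a connected component $R_y$ of $\mathcal M_y$ for each $y\in Y^\circ=\pi^{-1}(\Sigma^\circ)$, such that:*

*(a) near every point of $Y^\circ$, the map $\operatorname{ev}$ has a continuous section with values in the $R_y$;*

*(b) each $R_y$ contains a very free sphere whose derivative at $0$ vanishes.*

*If $Y$ is a product over a given dense Zariski open subset of $\Sigma$, that subset can be taken as $\Sigma^\circ$.*

*Proof.* Put $\Pi_y=\pi_0(\mathcal M_y)$. A *tree at $y$* is a map from a connected nodal curve of genus zero to a fibre of $\pi$, free on each component, with a smooth marked point $o$ sent to $y$. Constant components are allowed.

For such a map $c$ we have $H^1(c^*T(-o))=0$. So the stack of trees is smooth over $Y$, and reducible trees form a divisor in each fibre. Consequently $\Pi_y$ is also the set of deformation classes of trees at $y$. Joining two trees by a constant component carrying a new marked point makes $\Pi_y$ a commutative monoid. Call a class *very free* if it contains a very free sphere. A tree with a very free component has a very free class.

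Call a local choice $y\mapsto\alpha_y\in\Pi_y$ *continuous* if it is locally represented by a continuous section of $\operatorname{ev}$. By smoothness, continuous families of trees give continuous choices. In particular, products of continuous choices are continuous.

*A choice over an open set.* Restrict to an open $\Sigma^\circ$ over which the hypothesis holds. By quasi-compactness, there is a finite union $M$ of components of $\mathcal M|_{Y^\circ}$ whose very free members cover $Y^\circ$. It is invariant under reparametrization.

Over a dense Zariski open $U\subset Y^\circ$, the connected components of the fibres $M_y$ form a finite covering space. Let $e_y\in\Pi_y$ be the product of all components of $M_y$. Then $e$ is continuous on $U$. Shrink $\Sigma^\circ$ so that $U$ meets every fibre over it. In the product case $M$ and $U$ can be chosen to be products, and no shrinking is needed.

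Call $\alpha\in\Pi_y$ *good* if it is very free and extends to a continuous choice near $y$ that agrees with $e$ at the points of $U$.

*Good classes exist at every $y\in Y^\circ$.* Choose a very free $c\in M_y$ and $w\in\mathbb C^*$ with $c(w)\in U$. The sphere $c(\,\cdot+w)$ belongs to one component of $M_{c(w)}$. Attach to $c$, at $w$, a representative of the product of all the other components. Keep the marked point $0$. Deforming this tree gives a continuous very free choice near $y$.

Consider a nearby $y'\in U$ and the corresponding deformation $c'$ of $c$. Move $w$ to $0$ in the connected set $\mathbb C\cap c'^{-1}(U)$, following the components in the covering space. The class of the tree stays constant. In the limit it is the product of all components of $M_{y'}$, which is $e_{y'}$. So the class is good.

*All good classes at $y$ have the same square.* Let $\alpha,\beta$ be good and let $\gamma\in\Pi_y$ be very free. Choose $c\in\gamma$ meeting $U$. For small $w\ne0$ we have $c(w)\in U$, so the extensions of $\alpha$ and $\beta$ agree at $c(w)$. Attach them to $c$ at $w$ and let $w\to0$. This gives $\gamma\alpha=\gamma\beta$. Taking $\gamma=\alpha$ and $\gamma=\beta$, we find $\alpha^2=\alpha\beta=\beta^2$.

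Define $R_y=\alpha^2$ for any good $\alpha$. A good class extends to good classes at nearby points, which proves (a). If $c\in\alpha$ is very free, then $w\mapsto c(w^2)$ lies in $\alpha^2$, because based self-maps of $\mathbb P^1$ of degree two form a connected family. This proves (b). ∎

Fix a Riemannian metric on $Y$.

**Lemma 3.2.** *Let $\gamma:[0,1]\to Y^\circ$ be a path. For $i=0,1$, let $\sigma_i$ be a continuous section of $\operatorname{ev}$ near $\gamma(i)$, with $\sigma_i(\gamma(i))\in R_{\gamma(i)}$. Then there are $\eta>0$, a continuous map $s:[0,1]\to[0,1]$ fixing both endpoints, and a continuous family*
$$\sigma_t(y)\in\mathcal M_y,\qquad 0\le t\le1,\quad \operatorname{dist}\bigl(y,\gamma(s(t))\bigr)<\eta,$$
*which agrees with the given sections for $t=0,1$.*

*Proof.* Cover $\gamma$ by finitely many of the sections in Lemma 3.1(a). At the endpoints and at each change of section, pause and join the two spheres inside the connected manifold $R_y$. This lifts a reparametrization $\gamma\circ s$. Now apply (E) in $[0,1]\times Y^\circ$ to the graph of $\gamma\circ s$ together with small closed balls at its two ends. ∎

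## 4. Making a family holomorphic

**Proposition 4.1.** *In the situation of Lemma 3.1, let $b\in\Sigma^\circ$ and $r\in R_{y_0}$. Let $(P,Q)$ be a finite CW pair, and let $f:P\to\Gamma$ satisfy $f(Q)\subset\operatorname{Sec}$. Then there are $N$ and $\tilde f:P\to\operatorname{Sec}$ such that*
$$\tilde f\simeq S^Nf\ \text{ in }\Gamma,\qquad \tilde f|_Q\simeq S^N(f|_Q)\ \text{ in }\operatorname{Sec}.$$

The proof occupies this section.

### Step 1. The equation

Choose a piecewise smooth finite graph in $\Sigma$, with at least one edge, that contains $\Sigma\setminus\Sigma^\circ$, misses $b$, and has an open cell as complement. By uniformization, we may take this complement as the coordinate disc $D$. Thus $D\subset\Sigma^\circ$ and $D$ has full measure.

After a homotopy relative to $Q$, we may assume that $p\mapsto f_p$ is continuous into the space of smooth sections. Retracting a neighbourhood onto $Q$, we may also assume that $f_p\in\operatorname{Sec}$ for all $p$ in an open neighbourhood $Q^+$ of $Q$.

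There is a smooth map $\exp$, defined near the zero section of $T$, such that each $\exp_y$ is a local biholomorphism from $(T_y,0)$ to $(Y_{\pi(y)},y)$ with derivative the identity. To construct it, take holomorphic fibre coordinates $\varphi_\alpha$ and a partition of unity $\vartheta_\alpha$ on $Y$, and invert
$$y'\longmapsto\sum_\alpha\vartheta_\alpha(y)\,(d\varphi_\alpha|_{T_y})^{-1}\bigl(\varphi_\alpha(y')-\varphi_\alpha(y)\bigr).$$

Put $\Phi_p(z,\xi)=\exp_{f_p(z)}\xi$. For small $v\in W^{1,4}(\Sigma,f_p^*T)\subset C^0$ with $v(b)=0$, define
$$F_p(v)=(\partial_\xi\Phi_p)^{-1}\,\bar\partial\bigl(\Phi_p(\cdot,v)\bigr)\in L^4(\Sigma,\Lambda^{0,1}\otimes f_p^*T).$$
These function spaces form Banach bundles over $P$. Trivialize $f_p^*T$ over $D$ by radial parallel transport from $b$, and omit $d\bar z$ from the notation. Since $\Phi_p$ is holomorphic in $\xi$,
$$F_p(v)=\partial_{\bar z}v+A_p(z,v),\qquad A_p=(\partial_\xi\Phi_p)^{-1}\partial_{\bar z}\Phi_p,$$
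where $A_p$ is holomorphic in $\xi$. The same formula holds in any local frame on $\Sigma$.

Thus $F_p$ is holomorphic, and $dF_p(0)$ is a Cauchy–Riemann operator, hence Fredholm. For $p\in Q^+$ it is the Dolbeault operator on sections vanishing at $b$. It is then surjective, because $H^1(f_p^*T(-b))=0$.

Smooth forms compactly supported in $D^*$ are dense in $L^4$. By compactness of $P$, finitely many of them, $\mu_1,\dots,\mu_m$, span all the cokernels of the operators $dF_p(0)$. Choose $\psi:P\to[0,1]$ equal to $0$ near $Q$ and to $1$ outside $Q^+$. For $\theta\in\mathbb C^m$ put
$$\nu_p(z,\theta)=F_p(0)+\psi(p)\sum_k\theta_k\mu_k,\qquad \mathcal F_p(v,\theta)=F_p(v)-\nu_p(\cdot,\theta).\tag{1}$$
Then $\mathcal F_p(0)=0$, and $d\mathcal F_p(0)$ is surjective. A partition of unity on $P$ gives right inverses $I_p$ that are continuous in $p$. This has the following consequence.

**(P)** *Let $\mathcal F'_p$ be a continuous family of holomorphic maps with $\|\mathcal F'_p-\mathcal F_p\|\le\varepsilon$ on a ball of fixed radius. For small $\varepsilon$, there are zeros $(v_p,\theta_p)$ of $\mathcal F'_p$, continuous in $p$ and of norm $O(\varepsilon)$, at which $d\mathcal F'_p$ is surjective. They equal $0$ whenever $\mathcal F'_p(0)=0$.*

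Indeed, by the Cauchy estimates, $x\mapsto x-\mathcal F'_p(I_px)$ has derivative of norm at most $1/2$ on a smaller fixed ball. It moves $0$ by at most $\varepsilon$. The contraction principle gives all the assertions.

### Step 2. Confining the error

Choose a smooth cutoff $\chi$, compactly supported in $D^*$, such that $(1-\chi)F_p(0)$ is uniformly small in $L^4$. Apply (P) to $\mathcal F_p+(1-\chi)F_p(0)$. The solutions satisfy
$$F_p(v_p)=\chi F_p(0)+\psi(p)\sum_k\theta_{p,k}\mu_k .$$
By elliptic regularity they are smooth and depend continuously on $p$ in $C^\infty$. They vanish for $p\in Q^+$.

Replace $f_p$ by the homotopic family $\Phi_p(\cdot,v_p)$, and repeat the constructions of Step 1. Now every $f_p$ is holomorphic outside a fixed compact subset of $D^*$. Hence the function $\nu$ in (1) is supported, for all $\theta$, in a fixed compact set
$$K\subset(P\setminus Q)\times D^*.$$

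### Step 3. Local data

Fix $(p_0,z_0)\in K$. By Lemma 3.1(b), $R_{f_{p_0}(z_0)}$ contains a very free sphere with zero derivative at $0$. Take a holomorphic section of the first-jet map through this sphere. In a fibred chart $\Omega$ around $f_{p_0}(z_0)$, with coordinates $(z,y)$ in a disc times a ball, we get a holomorphic family of very free spheres
$$G(w;z,y,\beta)\in Y_z,\qquad w\in\mathbb P^1,\ (z,y)\in\Omega,\ \beta\in\mathbb C^n\text{ small}.$$
After shrinking its domain, its fibre coordinate satisfies, uniformly for small $w$,
$$G(w;z,y,\beta)=y+\beta w+O(|w|^2).\tag{2}$$

Apply Lemma 3.2 to the path $t\mapsto f_{p_0}(tz_0)$. At the start use the section $\sigma$ defining $S$, and at the end use $(z,y)\mapsto G(\cdot;z,y,0)$. This gives $s$, $\eta$ and $\sigma_t$.

Choose an open neighbourhood $P'\times K'$ of $(p_0,z_0)$, with $P'\cap Q=\emptyset$ and $K'\Subset D^*$. Take it so small that, for $(p,z)\in P'\times K'$, the point $f_p(z)$ stays in a compact subset of $\Omega$ and
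$$\operatorname{dist}\bigl(f_p(tz),f_{p_0}(tz_0)\bigr)<\eta/2\qquad(0\le t\le1).\tag{3}$$

Finitely many such sets $P_j\times K_j$ cover $K$. Denote their data by $\Omega_j,G_j,s_j,\eta_j,\sigma_{j,t}$. Choose:

- functions $\chi_j(p,z)\in[0,1]$, compactly supported in $P_j\times K_j$ and continuous in $p$ with values in $C^\infty$, such that $\sum_j\chi_j=1$ on $K$;
- continuous functions $\tau_j(p)\in[0,1]$, compactly supported in $P_j$, such that $\tau_j(p)=1$ whenever $\chi_j(p,\cdot)\not\equiv0$.

Finally, choose $\rho>0$ so small that, for $|\xi|\le3\rho$, the derivative $\partial_\xi\Phi_p$ is invertible, and $\Phi_p(z,\xi)$ stays in a compact subset of $\Omega_j$ when $p\in P_j$ and $z$ is near $\overline{K_j}$.

These choices are now fixed. The estimates below are uniform in $p$, in $z$, and in $|\xi|,|\theta|<2\rho$. Their constants do not depend on the small parameter $\delta$.

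### Step 4. Inserting bubbles

Let $\zeta_W$ be the Weierstrass zeta function of the lattice $\mathbb Z[i]$. Its quasi-periods are $\pi$ and $-i\pi$. So
$$h(z)=\zeta_W(z)/\pi-\bar z$$
is periodic, and $\partial_{\bar z}h=-1$ off the lattice.

Choose $c_j\in\mathbb C$ such that the translates $c_j+\mathbb Z[i]$ are disjoint, miss $0$, and have no two points of their union on the same ray from $0$. This excludes only countably many proper real algebraic subsets of choices. Set
$$\Lambda_j=\delta(c_j+\mathbb Z[i]),\qquad h_j(z)=\delta\,h(z/\delta-c_j),\qquad \ell=\delta^{4/3}.$$
Then $\partial_{\bar z}h_j=-1$ off $\Lambda_j$, and $|h_j|\le C\delta^2/\operatorname{dist}(z,\Lambda_j)$. The polar part of $h_j$ at $a\in\Lambda_j$ is $\delta^2/(\pi(z-a))$.

Let $a_1,\dots,a_N$ be the points of $\bigcup_j(\Lambda_j\cap K_j)$. Say that $a_i$ has *type* $j$ if it lies in $\Lambda_j$. Put $D_i=\{|z-a_i|\le2\ell\}$, and call $\{|z-a_i|\le\ell\}$ its *core*. The points $a_i$ are separated by a fixed multiple of $\delta$. Hence for small $\delta$ the concentric discs of radius $3\ell$ are disjoint, and
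$$\operatorname{area}\Bigl(\bigcup_iD_i\Bigr)=O(\delta^{-2}\ell^2)=O(\delta^{2/3}).\tag{4}$$

**The outer model.** Off the cores, put
$$q=\sum_j\chi_jh_j\nu_p,\qquad \Psi(z,\xi,\theta)=\Phi_p\bigl(z,\xi+q(z,\theta)\bigr).$$
Every point of $\Lambda_j$ close to the support of $\chi_j(p,\cdot)$ is one of the $a_i$. So $q=O(\delta^2/\ell)=O(\delta^{2/3})$, and $\partial_{\bar z}q=-\nu_p+O(\delta^{2/3})$. Therefore
$$(\partial_\xi\Psi)^{-1}\partial_{\bar z}\Psi=A_p(z,\xi+q)+\partial_{\bar z}q=A_p(z,\xi)-\nu_p(z,\theta)+O(\delta^{2/3}).\tag{5}$$
If $\chi_j(p,\cdot)\equiv0$, these definitions and estimates also hold on the cores of type $j$.

**The inner model.** Let $a=a_i$ have type $j$, let $p\in P_j$, and write $\zeta=z-a$. We compute in the fibre coordinate of $\Omega_j$. On $D_i$, write
$$q=\frac{\delta^2\chi_j\nu_p}{\pi\zeta}+q^0 .$$
The function $q^0$ is smooth, is $O(\delta)$, and has bounded first derivatives in $z$. Define
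$$y=\Phi_p\bigl(a,\xi+q^0(a,\theta)\bigr),\qquad u=\partial_\xi\Phi_p\bigl(a,\xi+q^0(a,\theta)\bigr)\,\nu_p(a,\theta).$$
These are bounded holomorphic functions of $(\xi,\theta)$, independent of $z$. Since $(\delta^2/\ell)^2=\ell$, Taylor's formula gives
$$\Psi=y+\frac{\delta^2\chi_j(p,a)}{\pi\zeta}\,u+O(\ell)\qquad(\ell\le|\zeta|\le2\ell).\tag{6}$$

Fix a constant $L$, independent of $\delta$, so large that $u/L$ always lies in the ball of allowed parameters $\beta$. Put
$$\lambda_i(p)=\frac{L\delta^2}{\pi}\sqrt{\chi_j(p,a)},\qquad \beta=\frac{\sqrt{\chi_j(p,a)}}{L}\,u,$$
$$H(z,\xi,\theta)=G_j\bigl(\lambda_i(p)/\zeta;\,z,y,\beta\bigr).$$
If $\lambda_i(p)=0$, then $\beta=0$ and we read this as $H=y$. In all cases $H$ is a holomorphic map to $Y$ in $(z,\xi,\theta)$, including at $z=a$.

By (2) and (6),
$$H-\Psi=O(\ell)\tag{7}$$
on the annulus $\ell\le|\zeta|\le2\ell$. If $\chi_j(p,\cdot)\equiv0$, then (7) holds on all of $D_i$.

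**Patching.** Let $\omega$ be a smooth cutoff, equal to $1$ near the core and to $0$ near $\partial D_i$, with $|d\omega|=O(1/\ell)$. On $D_i$ set
$$\Phi_p^\delta=\Psi+\tau_j(p)\,\omega\,(H-\Psi).$$
This means $H$ where $\tau_j\omega=1$, and $\Psi$ where $\tau_j\omega=0$. At all other points (7) applies, so the formula makes sense in the chart. Outside the discs set $\Phi^\delta_p=\Psi$. This equals $\Phi_p$ outside a fixed compact subset of $D^*$, so it extends over $\Sigma$.

On the cores of type $j$ with $\tau_j(p)=1$, define $A_p^\delta=0$. Everywhere else, (7) and the Cauchy estimates show that $\partial_\xi\Phi_p^\delta$ has a uniformly bounded inverse for $|\xi|,|\theta|<\rho$. There we define $A^\delta_p=(\partial_\xi\Phi^\delta_p)^{-1}\partial_{\bar z}\Phi^\delta_p$. In both cases
$$\partial_{\bar z}\Phi_p^\delta=\partial_\xi\Phi_p^\delta\cdot A_p^\delta.\tag{8}$$

The coefficient $A_p^\delta$ is holomorphic in $(\xi,\theta)$. It is uniformly bounded, by (5), (7) and the identity
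$$\partial_{\bar z}\Phi_p^\delta=(1-\tau_j\omega)\,\partial_{\bar z}\Psi+\tau_j(\partial_{\bar z}\omega)(H-\Psi).$$
The identity also shows that $A^\delta_p\to0$ on a core as $\tau_j(p)\to1$ from below. So $A^\delta_p$ is continuous in all variables, including $p$.

### Step 5. Solving the equation

Define $\mathcal F^\delta_p(v,\theta)=\partial_{\bar z}v+A_p^\delta(z,v,\theta)$ on $D$, extended by $F_p(v)$. Off the discs $D_i$, it differs from $\mathcal F_p$ by $O(\delta^{2/3})$, by (5). On the discs the difference is bounded. By (4),
$$\|\mathcal F_p^\delta-\mathcal F_p\|_{L^4}=O(\delta^{1/6})$$
on a ball of fixed radius.

For small $\delta$, (P) gives a continuous family of zeros $(v_p,\theta_p)$ of norm $O(\delta^{1/6})$. They vanish for $p\in Q$, where $\Phi_p^\delta=\Phi_p$. By (8),
$$\bar\partial\bigl(\Phi_p^\delta(\cdot,v,\theta)\bigr)=\partial_\xi\Phi^\delta_p\cdot\mathcal F_p^\delta(v,\theta).\tag{9}$$
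Hence $g_p=\Phi^\delta_p(\cdot,v_p,\theta_p)$ is a holomorphic section, and so an algebraic one. It satisfies $g_p(b)=y_0$, and
$$\operatorname{dist}(g_p(z),f_p(z))=O(\delta^{1/6})\quad\text{outside the cores with }\lambda_i(p)>0.\tag{10}$$

We claim that $g_p\in\operatorname{Sec}$. Differentiate (9) at $(v_p,\theta_p)$, where $d\mathcal F_p^\delta$ is surjective. It follows that every form $\partial_\xi\Phi_p^\delta\cdot\mu$, with $\mu\in L^4$, is $\bar\partial$ of a section of $g_p^*T$ vanishing at $b$. By Stokes' theorem, any element of $H^0(g_p^*T^\vee\otimes K_\Sigma(b))$ annihilates these forms. It therefore vanishes on the nonempty open set where $\partial_\xi\Phi_p^\delta$ is invertible, so it is zero. Serre duality proves the claim.

### Step 6. Keeping the number of bubbles constant

The sections $g_p$ are not continuous in $p$, since a bubble splits off when $\lambda_i(p)$ tends to zero. We complete them to a comb family.

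Choose tiny closed discs $D_i'\subset D_i$ about $a_i$ that miss all segments $[0,a_k]$ with $k\ne i$. This is possible because the $a_i$ lie on different rays. Let $\kappa$ be a homeomorphism of $D$ that is supported in the discs of radius $3\ell$ about the $a_i$, fixes each $a_i$, and maps $D_i'$ onto $D_i$. The tracks $\kappa((0,a_i])$ are pairwise disjoint, and the $i$-th track misses $D_k$ for $k\neq i$.

For $a_i$ of type $j$, define its position at the parameter $p$ by
$$a_i(p)=\kappa\bigl(\max\{\delta,\,s_j(\tau_j(p))\}\,a_i\bigr).$$
These are $N$ distinct points of $D^*$. We have $a_i(p)=a_i$ if $\tau_j(p)=1$, and $a_i(p)=\delta a_i$ if $\tau_j(p)=0$. In general,
$$a_i(p)=s_j(\tau_j(p))\,a_i+O(\delta).\tag{11}$$

Extend $\lambda_i$ by zero outside $P_j$. Define $c_p:C_{a(p),\lambda(p)}\to Y$ to be $g_p$ on $\Sigma$. When $\lambda_i(p)=0$, let the $i$-th tooth be
$$\sigma_{j,\tau_j(p)}\bigl(g_p(a_i(p))\bigr),\tag{12}$$
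where $\sigma_{j,0}$ is the section $\sigma$ on all of $W$. For $p\in P_j$ and small $\delta$, this is defined by (3), (10) and (11). For $p\notin P_j$, it is defined because $g_p(\delta a_i)$ is close to $y_0$.

We check continuity at the $i$-th bubble on two closed sets that cover $P$.

- On $\{\tau_j=1\}$, the map over the core is $G_j(w;z,y,\beta)$ on the curve $(z-a_i)w=\lambda_i(p)$. Here $y$ and $\beta$ are evaluated at $(v_p(z),\theta_p)$. This is jointly continuous. If $\lambda_i(p)=0$, then $\beta=0$, so its tooth is exactly (12).
- On the closure of $\{\tau_j<1\}$, we have $\chi_j(p,\cdot)\equiv0$. So $g_p(z)$ is jointly continuous on $D_i$ and near the whole $i$-th track. Hence (12) is continuous.

Thus $c$ is a comb family. It is regular, because $g_p\in\operatorname{Sec}$ and all teeth are free. Let $\tilde f:P\to\operatorname{Sec}$ be its smoothing.

### Step 7. The homotopy classes

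Let $c^0$ be the comb family obtained from $f_p$ by attaching the teeth $\sigma(f_p(\delta a_i))$ at the points $\delta a_i$. For small $\delta$, Lemma 2.1 gives $[c^0]=S^Nf$. Over $Q$ we have $c=c^0$. Hence $\tilde f|_Q\simeq S^N(f|_Q)$ in $\operatorname{Sec}$.

Over $P$, deform the data in three stages, always attaching the teeth by rule (12):

1. Scale $(v_p,\theta_p)$ to zero.
2. Scale all the $\chi_j$ to zero.
3. Scale all the $\tau_j$ to zero.

The estimates (6), (7) and (10) use neither the differential equation nor the identity $\sum\chi_j=1$. They therefore hold throughout. So does the condition that $\tau_j(p)=1$ whenever $\chi_j(p,\cdot)\not\equiv0$. The construction of Step 6 thus gives a homotopy of continuous comb families from $c$ to $c^0$. Hence $\tilde f\simeq S^Nf$ in $\Gamma$. This proves Proposition 4.1. ∎

## 5. Proofs of the main results

We first remove the covering hypothesis of Lemma 3.1. For projective varieties the next statement is classical [Ko, IV.3.9].

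**Proposition 5.1.** *Let $V$ be a smooth irreducible quasi-projective variety containing a very free rational curve. Then $\pi_1(V)$ is finite, and every point of $V$ lies on a very free rational curve in $V$.*

*Proof.* The first assertion is standard. Take a component $M$ of the space of very free curves sending $0$ to a fixed point. The evaluation $M\times\mathbb P^1\to V$ is dominant, so the image of its fundamental group has finite index. That image is trivial, because $M\times\{0\}$ is contracted.

Let $U\subset V$ be the open set swept out by very free curves. These curves lie in $U$, so $\pi_1(U)$ is finite too. Suppose $x\in V\setminus U$. Choose a holomorphic germ $\varphi:(\mathbb C,0)\to(V,x)$ with $\varphi(t)\in U$ for $t\ne0$. After replacing $t$ by a power, the image of a small circle is null-homotopic in $U$. So $\varphi$ extends to a continuous map $\mathbb P^1\to V$ that sends $\mathbb P^1\setminus\{0\}$ into $U$.

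Blow up $(0,x)$ in $\mathbb P^1\times V$ and delete the strict transform of the fibre. Do this $k$ times in all, following the graph of $\varphi$. The result is smooth over $\mathbb P^1$. Near its central fibre it has coordinates $(t,y')$ with $y=\varphi(t)+t^ky'$.

Choose a local function that vanishes on $V\setminus U$ and has finite order $d$ along $\varphi$. If $k>d$, its pullback is $t^d$ times a unit near the central fibre. So $(\mathbb P^1\setminus\{0\})\times(V\setminus U)$ is closed in the new model. Let $Y$ be its complement.

Over $\mathbb P^1\setminus\{0\}$, the variety $Y$ is a product with fibre $U$, and $\varphi$ gives a continuous section of $Y$. Apply Proposition 4.1 with $b=\infty$, $P$ a point and $Q=\emptyset$. We get a morphism $g:\mathbb P^1\to V$ with $g(0)=x$. The relative tangent bundle along the corresponding section is $g^*T_V(-k)$, so $H^1(g^*T_V(-k-1))=0$. Thus $g$ is very free, contradicting $x\notin U$. ∎

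**Proof of Theorem B.** By Proposition 5.1, Lemma 3.1 applies. Take $b\in\Sigma^\circ$ and a very free $r\in R_{y_0}$. In the product case $\Sigma^\circ=\Sigma$.

(1) Proposition 4.1 for $(P,\emptyset)$ gives surjectivity. For $(P\times[0,1],P\times\{0,1\})$ it gives injectivity.

(2) Every homology class comes from a finite complex, so (1) gives surjectivity. Suppose a class carried by a map $Q\to\operatorname{Sec}$ dies in $\Gamma$. Then $Q\to\Gamma$ extends to a finite complex $P\supset Q$ in which the class dies. Proposition 4.1 shows that some $S^N$ kills it in $\operatorname{Sec}$.

(3) Each component of $\operatorname{Sec}$ is a quasi-projective variety, so it has the homotopy type of a finite complex. Therefore $S$ is induced by a self-map of $\operatorname{Sec}$. If $\iota:\operatorname{Sec}\to\Gamma$ is the inclusion, the maps $S^{-N}\iota$ define a map $\operatorname{Sec}_\infty\to\Gamma$. By (1), it is bijective on free homotopy classes from finite complexes. In particular, it is bijective on $\pi_0$ and injective on all homotopy groups.

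Since $\pi_1(V)$ is finite, all homotopy groups of $V$ are finitely generated. Restrict maps to the one-skeleton of $\Sigma$, which has genus $g$. This exhibits the fundamental group of each component of $\Gamma$ as an extension of a subgroup of $\pi_2(V)^{2g}$ by a quotient of $\pi_3(V)$. So that group is finitely generated.

A finite wedge of circles representing generators lifts to $\operatorname{Sec}_\infty$ up to free homotopy. The image on $\pi_1$ therefore contains a simultaneous conjugate of a generating set, so it is the whole group. Every class in $\pi_k(\Gamma)$ lifts up to the action of $\pi_1(\Gamma)$, and hence lifts. The map is thus a weak equivalence. Both spaces have CW homotopy type, so it is a homotopy equivalence. ∎

**Proof of Theorem A.** Take $Y=\mathbb P^1\times X$. As $x_0$ is very general, $\operatorname{Sec}=\operatorname{Hol}(X)$.

A rationally connected $X$ contains a very free curve [Ko, IV.3.7], so Theorem B gives (1)⇒(2). The gluing maps commute and act invertibly on $H_*(\Omega^2X)$, by Lemma 2.1. This gives (2)⇒(3).

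Assume (3). In degree zero it implies that rational curves through $x_0$ generate $\pi_2(X)=H_2(X;\mathbb Z)$. Let $X^0\to Z^0$ be the maximal rationally connected fibration, a proper morphism on an open subset of $X$. Every rational curve through $x_0$ lies in the fibre through $x_0$ [Ko, IV.5].

If $\dim Z^0>0$, pull back a nonzero effective divisor missing the image of $x_0$, and take its closure in $X$. This divisor has degree zero on all those curves, hence on $H_2(X;\mathbb Z)$. That is impossible for a nonzero effective divisor on a projective manifold. So $Z^0$ is a point and $X$ is rationally connected. ∎

**Proof of Corollary C.** By Xu's theorem [Xu], the smooth locus of a klt Fano variety contains a very free rational curve. Apply Proposition 5.1 and Theorem B(3). ∎

**Proof of Corollary D.** The space $\Omega^2_\alpha X$ is equivalent to a connected H-space with finitely generated homotopy groups. So it has a CW model with finite skeleta. Let $P$ be the $(k+1)$-skeleton.

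For all large $N$, the translate $P\to\Omega^2_{\alpha+N[r]}X$ factors up to homotopy through $\operatorname{Hol}_{\alpha+N[r]}(X)$. It is an isomorphism on $H_k$, which gives the splitting. The kernel is finitely generated and dies in the telescope, so a single power of $S_r$ kills it. ∎
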